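\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\NN{{\mathbb N}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cY{{\mathcal Y}}
\def\cZ{{\mathcal Z}}
\def\fa{{\mathfrak a}}
\def\fm{{\mathfrak m}}
\def\fn{{\mathfrak n}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\Ainf{{\mathbb A}_{\rm inf}}
\def\OB{\cO{\mathbb B}_{\rm dR}}
\def\pH{{}^{\rm p}\!H}
\def\pD{{}^{\rm p}\!D}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Rlim}{Rlim}

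\newtheorem{Teo}{Theorem}[section]
\newtheorem{Lemma}[Teo]{Lemma}
\newtheorem{Prop}[Teo]{Proposition}
\newtheorem{Cor}[Teo]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Teo]{Definition}
\newtheorem{Rem}[Teo]{Remark}
\newtheorem{Hyp}[Teo]{Hypothesis}

\begin{document}
\title{On finiteness properties of local cohomology over regular rings, up to bounded torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $R$ be a Noetherian regular ring of finite Krull dimension, not assumed to be local, excellent or unramified. We show that every local cohomology module $H^i_I(R)$ has a submodule, killed by a nonzero integer, such that the quotient has finitely many associated primes. We also show that the support of $H^i_I(R)$ is closed. The hypothesis on the dimension is needed only for the primes of residual characteristic zero. In particular, over every Noetherian regular ring, all but finitely many prime integers are nonzerodivisors on $H^i_I(R)$.
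\end{abstract}

\section{Introduction}

Let $R$ be a regular ring, always assumed Noetherian, and let $I\subset R$ be an ideal. We are concerned with the following two properties, the first of which implies the second.
\begin{itemize}
\item[(A)] $H^i_I(R)$ has finitely many associated primes;
\item[(S)] the support of $H^i_I(R)$ is Zariski closed.
\end{itemize}
Property (A) holds in positive characteristic \cite{HS}, for local rings of equal characteristic $0$ \cite{Ly1}, for unramified local rings \cite{Ly3}, and for smooth $\ZZ$-algebras \cite{BBLSZ}. A preprint of Murayama \cite{Mu} treats excellent rings of finite dimension such that $R/pR$ is regular and $F$-finite for every prime integer $p$. For an arbitrary regular local ring of mixed characteristic $p$, N\'u\~nez-Betancourt proved that only finitely many associated primes of $H^i_I(R)$ avoid $p$ \cite[Theorem 1.2]{NB}. Equivalently, (A) holds once all the $p$-power torsion is discarded. Ma has recently shown that (A) itself fails for some ramified regular local rings \cite{Ma}.

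Property (S) is the subject of a question of Huneke and Lyubeznik. It holds for hypersurfaces of positive characteristic \cite{HN,KZ}, and Bhatt and Ma have shown that it fails for some normal domains \cite{BM}.

We prove that it is enough to discard torsion of bounded exponent, and that this can be done globally, for all prime integers at once.

\begin{Teo}\label{MainOne}
Let $R$ be a regular ring, let $I\subset R$ be an ideal, and let $H=H^i_I(R)$. There is a submodule $B\subset H$ with the following properties:
\begin{itemize}
\item[\rm(1)] $B$ is killed by a nonzero integer;
\item[\rm(2)] $\Supp B$ is closed, and $R_Q$ is ramified of mixed characteristic for every $Q\in\Supp B$;
\item[\rm(3)] only finitely many associated primes of $H/B$ contain a prime integer;
\item[\rm(4)] if $R\otimes\QQ$ has finite Krull dimension, then $\Ass(H/B)$ is finite.
\end{itemize}
In particular, all but finitely many prime integers are nonzerodivisors on $H$.
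\end{Teo}

For a local ring, (1) and (4) imply \cite[Theorem 1.2]{NB}. Ma's examples show that one cannot take $B=0$. The last assertion extends a theorem of \cite{BBLSZ} from smooth $\ZZ$-algebras to all regular rings, including those that are ramified at infinitely many prime integers.

\begin{Teo}\label{MainTwo}
Let $R$ be a regular ring of finite Krull dimension. Then $\Supp H^i_I(R)$ is closed for every $i\in\NN$ and every ideal $I\subset R$. Equivalently, $H^i_I(R)$ has finitely many minimal primes.
\end{Teo}

We have not removed the hypothesis on the dimension from Theorem \ref{MainOne}(4) or Theorem \ref{MainTwo}. It is used only in Section 4, which deals with $\QQ$-algebras.

The main step concerns a regular hypersurface $A/gA$ in an unramified ring $A$. We show that $H^i_I(A)/gH^i_I(A)$ is killed by a power of $p$ whenever $g\in I$ (Theorem \ref{Bounded}). These cokernels are the completions of $B$. The proof combines Lyubeznik's $F$-modules with $p$-adic Hodge theory. It rests on Bhatt's theorem that absolute integral closures are Cohen--Macaulay, and our use of perverse sheaves follows the $p$-adic Riemann--Hilbert functor of Bhatt and Lurie described in \cite{Bh1}. Thickenings similar to our sheaves $\cP_b$ were combined with Bhatt's theorem by Dai and Yang \cite{DY} to prove a vanishing theorem for ramified regular local rings.

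In Section 2, we study torsion modules with a Frobenius structure. In Section 3, we prove the result on hypersurfaces. Section 4 treats rings containing $\QQ$. In Section 5, we descend from the completions to an arbitrary regular ring and prove both theorems.

We write $M[\fa]$ for the submodule of $M$ killed by $\fa$, and $\kappa(\fp)$ for the residue field at $\fp$. Koszul cohomology on a sequence $f=f_1,\dots,f_r$ is denoted by $H^i(f;R)$.

\section{Unit modules}

Fix a prime integer $p$. An \emph{$F$-module} over a regular ring of characteristic $p$ is a module $\cM$ with an isomorphism $\cM\cong F^*\cM$, which we treat as an identification. A \emph{root} is a finitely generated submodule $N$ such that $N\subset F^*N$ and $\cM=\bigcup_eF^{e*}N$. The $F$-module is \emph{$F$-finite} if it has a root. We recall the following facts.

\begin{Teo}[{\cite[\S\S1--3]{Ly2}, \cite[Cor.~4.4]{ABL}}]\label{Fmod}
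\hfill
\begin{itemize}
\item[\rm(a)] $F$-finite modules are closed under $F$-submodules, quotients and extensions. The intersection of a root with an $F$-submodule is a root of that submodule, and the image of a root in a quotient is a root of the quotient. A module and its root have the same associated primes.
\item[\rm(b)] The image of Koszul cohomology in local cohomology is a root.
\item[\rm(c)] Over $k[[x_1,\dots,x_n]]$, or over a regular algebra of finite type over a field $k$, every $F$-finite module has finite length as an $F$-module.
\item[\rm(d)] Over $k[[x_1,\dots,x_n]]$ with $k$ perfect, an $F$-finite module has a root that is contained in all of its roots. This root generates the module over the ring of differential operators.
\end{itemize}
\end{Teo}

The next observation is the one behind the results on hypersurfaces in \cite{HN,KZ}.

\begin{Lemma}\label{RootDiv}
Let $N$ be a root of $\cM$ and let $g$ be an element of the ring. If $N\subset g\cM$, then $\cM=g\cM$.
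\end{Lemma}
\begin{proof}
We have $F^{e*}N\subset g^{p^e}\cM$ for every $e$.
\end{proof}

\begin{Def}
A \emph{model} is a pair $(S,g)$, where $S$ is \'etale over $\ZZ_{(p)}[x_1,\dots,x_n]$ and $g\in S$ satisfies $g\notin\fq^2S_\fq$ for every prime $\fq$. In particular, $S/gS$ is regular.
\end{Def}

Suppose that $\fq$ contains $p$ and $g$. Since $\FF_p$ is perfect, the kernel of the map $\fq S_\fq/\fq^2S_\fq\to\Omega_S\otimes\kappa(\fq)$ is spanned by $p$. Therefore
\begin{equation}\label{Dich}
dg\neq0\ \text{ in }\Omega_S\otimes\kappa(\fq),\qquad\text{or}\qquad g\equiv(\text{unit})\cdot p \pmod{\fq^2S_\fq}.
\end{equation}

\begin{Hyp}\label{H}
The pair $(A,g)$ is of one of the following kinds:
\begin{itemize}
\item[\rm(1)] $A$ is the $p$-adic completion of $S$, for a model $(S,g)$;
\item[\rm(2)] $A=W(k)[[x_1,\dots,x_n]]$, with $k$ perfect of characteristic $p$, and $g\in\fm_A\setminus\fm_A^2$.
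\end{itemize}
We denote by $\varphi$ the lift of Frobenius to $A$ with $\varphi(x_l)=x_l^p$. It is finite and faithfully flat.
\end{Hyp}

\begin{Def}
A \emph{unit module} is a $p$-power torsion $A$-module $T$ with an isomorphism $T\cong\varphi^*T$. It is \emph{cofinite} if the $F$-module $T[p]$ is $F$-finite.
\end{Def}

Kernels and images of morphisms of unit modules are unit modules, and a unit submodule of a cofinite module is cofinite. The ideals $I$ and $\varphi(I)A$ have the same radical modulo $p$, so $H^i_I(A/p^k)$ and $H^i_I(A[1/p]/A)$ are unit modules. The latter is cofinite, because its $p$-torsion is a quotient of $H^i_I(A/p)$.

\begin{Rem}\label{Crystal}
Every element of $\varphi^e(A)$ has the form $\sum_{j=0}^ep^ja_j^{p^{e-j}}$. Hence, if two ring maps $\sigma,\tau$ from $A$ to a $\ZZ/p^k$-algebra agree modulo a nilpotent ideal, then $\sigma\varphi^e=\tau\varphi^e$ for $e\gg0$. For a unit module $T$ killed by $p^k$, this gives a canonical isomorphism $\sigma^*T\cong\tau^*T$. We use it in two ways, passing to the limit over $k$.

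First, take the inclusion and the Taylor map $x\mapsto x+\varepsilon$ into $A[\varepsilon]/(p^k,(\varepsilon)^N)$. We obtain an action of the operators $\partial^{[\beta]}=\partial^\beta/\beta!$ on every unit module $T$. It satisfies the Leibniz rule, and on $T[p]$ it is the usual action on an $F$-module.

Second, let $h:A_1\to A_2$ be any homomorphism between rings as in Hypothesis \ref{H}, and take $\sigma=\varphi h$, $\tau=h\varphi$. We see that $h^*$ preserves unit modules. The base change maps on local cohomology are morphisms of unit modules, since all the identifications involved are base change maps. In particular, the notion of unit module does not depend on the coordinates.
\end{Rem}

\begin{Prop}\label{Key}
Let $(A,g)$ satisfy Hypothesis \ref{H}. Let $T$ be a cofinite unit module in which every element is killed by a power of $g$. Then $p^cT\subset gT$ for some $c\in\NN$.
\end{Prop}
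\begin{proof}
The descending chain $(p^cT)[p]$ stabilizes by Theorem \ref{Fmod}(c). For large $c$, every element of order $p$ in $p^cT$ is therefore divisible in $p^cT$ by all powers of $p$. Induction on the order of an element shows that $p^cT$ is $p$-divisible. Thus we may assume that $T=pT$, and we prove that $T=gT$.

This can be checked after completing at a maximal ideal containing $g$, so we may assume that we are in case (2). Replacing some $x_l$ by $x_l-p$ if necessary, we may assume that $g$ is a unit multiple of $p$ modulo $(x_1,\dots,x_n)$. Then
$$g':=\varphi(g)=g^p+pu,\qquad u\in A^\times .$$
Let $\fa=(p,g)$, so that $\varphi^e(\fa)A=(p,g^{p^e})$. For $k\in\NN$, put $N_k=p^k\,T[\fa^{k+1}]\subset T[p]$. By flatness,
$$F^{e*}N_k=p^k\,T[(p,g^{p^e})^{k+1}].$$
These modules increase with $e$, and their union is $p^kT[p^{k+1}]=T[p]$. Let $N$ be the smallest root of $T[p]$. Then $N\cap N_k$ is also a root, and so $N\subset N_k$ for every $k$.

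Let $t\in N$, and write $t=p^kt_k$ with $g^{k+1}t_k=0$. Then
$$u^kt=(g'-g^p)^kt_k\in (g')^{k-\lfloor k/p\rfloor}\,T .$$
It follows that $N\subset\bigcap_m(g')^mT$. This intersection is stable under the operators $\partial^{[\beta]}$ by the Leibniz rule. Theorem \ref{Fmod}(d) now gives $T[p]\subset g'T$. As $T=pT$, this implies that $p$ is injective on the $p$-power torsion module $T/g'T$. Hence $\varphi^*(T/gT)=T/g'T=0$, and so $T=gT$.
\end{proof}

We need a criterion for $F$-finiteness. The counting in its proof is that of Bavula and Lyubeznik \cite{Ba,Ly4}.

\begin{Lemma}\label{Growth}
Let $\cM$ be an $F$-module over $\FF_p[x_1,\dots,x_n]$. Suppose that $\cM$ is an increasing union of subspaces $\cM_k$ such that $x^\alpha\partial^{[\beta]}\cM_k\subset\cM_{k+|\alpha|+|\beta|}$ and $\dim\cM_k\leq C(k+1)^n$. Then $\cM$ is $F$-finite.
\end{Lemma}
\begin{proof}
Let $\fp$ be a prime, and let $z_1,\dots,z_m\in\cM[\fp]$ be linearly independent over $\kappa(\fp)$ in $\cM_\fp$. Renumber the variables so that $x_1,\dots,x_d$ is a separating transcendence basis of $\kappa(\fp)$. After localizing at $\fp$, choose $y_{d+1},\dots,y_n\in\fp$ with $\partial_ay_b\equiv\delta_{ab}$ modulo $\fp$ for $a,b>d$. For multi-indices $\beta,\beta'$ in the last $n-d$ variables with $|\beta'|\le|\beta|$, we have $y^\beta\partial^{[\beta']}z_j=\pm\delta_{\beta\beta'}z_j$. Hence the elements $x^\alpha\partial^{[\beta]}z_j$, with $\alpha$ in the first $d$ variables, are linearly independent over $\FF_p$. So $\dim\cM_k\geq m\binom{k-k_0+n}{n}$ for some $k_0$ and all $k\ge k_0$. This gives $m\leq n!\,C$. The same estimate, with $m=1$, applies to every nonzero subquotient of $\cM$ with its induced filtration. Thus $\cM$ has length at most $n!\,C$ as an $F$-module.

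By induction on the length, it suffices to find a nonzero $F$-finite submodule when $\cM\neq0$. Let $\fp$ be maximal in $\Ass\cM$ and let $\cM'=H^0_\fp(\cM)$, whose only associated prime is $\fp$. By the first paragraph, there is a finitely generated $N\subset\cM'[\fp]$ with $N_\fp=\cM'_\fp[\fp]$. Since $F^*N_\fp=\cM'_\fp[\fp^{[p]}]$, we have $vN\subset F^*N$ for some $v\notin\fp$. Then $v^{-1}N\subset F^*(v^{-1}N)$, so $v^{-1}N$ is a root of an $F$-submodule of $\cM'_v$. Its intersection with $\cM'$ is nonzero and $F$-finite.
\end{proof}

\section{Regular hypersurfaces in unramified rings}

Most of this section is devoted to the following statement.

\begin{Teo}\label{Lattice}
Let $(S,g)$ be a model, let $A$ be the $p$-adic completion of $S$, and let $I\subset S$ be an ideal containing $g$. There is a map of $A$-modules $\alpha:L\to H^i_I(A)$ such that:
\begin{itemize}
\item[\rm(1)] $L=gL$;
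\item[\rm(2)] $\alpha[1/p]$ is an isomorphism;
\item[\rm(3)] $L\otimes\QQ_p/\ZZ_p$ is a cofinite unit module, and its map to $H^i_I(A[1/p]/A)$ is a morphism of unit modules.
\end{itemize}
\end{Teo}

We start with a consequence of the decomposition theorem. Perverse sheaves are taken for the middle perversity.

\begin{Lemma}\label{Devissage}
Let $Z$ be a quasi-projective scheme over a subfield $k\subset\CC$. Then $\pH^j(\QQ_{p,Z})$ has a finite filtration whose factors are direct summands of complexes $R\pi_*\QQ_{p,Y}[m]$, where $Y$ is smooth, $\pi:Y\to Z$ is projective, and $m\leq j$. The same holds for the mixed Hodge module $\pH^j(\QQ^H_{Z_\CC})$.
\end{Lemma}
\begin{proof}
Let $Y$ be reduced and projective over $Z$. Choose a projective resolution $\widetilde Y\to Y$ that is an isomorphism outside a nowhere dense closed set $Y'$, whose preimage is $Y''$. In both theories there is a triangle
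$$R\pi_*\QQ_Y\to R\pi_*\QQ_{\widetilde Y}\oplus R\pi_*\QQ_{Y'}\to R\pi_*\QQ_{Y''}.$$
By induction on $\dim Y$, the object $\pH^j(R\pi_*\QQ_Y)$ is filtered by subquotients of objects $P=\pH^m(R\pi_*\QQ_{Y_1})$ with $Y_1$ smooth and connected and $m\leq j$. The filtrations in the two theories correspond under the comparison isomorphism. So these subquotients are defined over $k$ and underlie Hodge modules.

By the relative hard Lefschetz theorem, $P$ is a direct summand of $R\pi_*\QQ_{Y_1}[m]$. The Lefschetz decomposition and Poincar\'e duality give a pairing on $P$ that is defined over $k$, and over $\CC$ it is a polarization \cite[Th\'eor\`eme 5.3.1]{Sa1}. A polarization is nondegenerate on every Hodge submodule. Taking orthogonal complements shows that our subquotients are direct summands of $P$ in both theories.
\end{proof}

We now fix notation for the proof of Theorem \ref{Lattice}. Let $X=\Spec(S\otimes\QQ_p)$ and let $Z\subset X$ be the reduced subscheme defined by $I$. For $Y$ proper over $Z$, we write $\cY$ for the part of its analytification that lies over the affinoid of $A[1/p]$. Let $K_\infty$ be the completed cyclotomic $\ZZ_p$-extension of $\QQ_p$, let $\gamma$ be a topological generator of its Galois group, and let $\cZ_\infty=\cZ_{K_\infty}$. Put $A_{\rm inf}=W(\cO_{K_\infty}^\flat)$ and let $\xi$ generate the kernel of $A_{\rm inf}\to\cO_{K_\infty}$. For a pseudo-uniformizer $\varpi$ of $K_\infty^\flat$, the elements $[\varpi^{1/p^e}]$ generate a flat idempotent ideal $\fn\subset A_{\rm inf}$, which is stable under $\gamma$ and Frobenius. \emph{Almost zero} means killed by $\fn$.

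We use the pro-\'etale sheaves $\widehat\cO^+$, $\widehat\cO$, $\Ainf$, $\OB^+$ and $\OB$ of \cite{Sc1}. Set
$$J=\ker(\Ainf\otimes_\ZZ S\to\widehat\cO^+),\qquad \cP_b=(\Ainf\otimes_\ZZ S)/J^b,\qquad \cE=J/J^2 .$$
Since $S$ is smooth, $J^a/J^{a+1}=\Sym^a\cE$, and on $\cZ_\infty$ there is an exact sequence
\begin{equation}\label{Faltings}
0\to\widehat\cO^+\cdot\xi\to\cE\to\widehat\cO^+\otimes_S\Omega_S\to0 .
\end{equation}
Thus $\cP_b$ has a finite filtration with factors $\widehat\cO^+$. In particular, it is $p$-adically complete and is a sheaf of $A$-algebras. For $\cF\in D^b_c(Z,\ZZ_p)$ and a $p$-torsion free sheaf $\cP$, we write
$$\Phi(\cF,\cP)=\Rlim_k R\Gamma(\cZ_\infty,\cF\otimes^L\cP/p^k).$$
We define
$$\Phi_b(\cF)=\Phi(\cF,\cP_b),\qquad E(\cF)=\varinjlim_b\RHom_A(\Phi_b(\cF),A).$$
These complexes carry actions of $A_{\rm inf}$ and $\gamma$. Since $I\subset J$, there are natural maps $A/I^bA\to\Phi_b(\ZZ_p)$. They induce a $\gamma$-invariant map
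$$\alpha:E(\ZZ_p)\to R\Gamma_I(A).$$

We will use the following three theorems.
\begin{itemize}
\item[(i)] For a proper map $\pi:Y\to Z$, the map $R\pi_*\FF_p\otimes\cO^+/p\to R\pi_*(\cO^+/p)$ is an almost isomorphism \cite[Theorem 3.13]{Sc2}.
\item[(ii)] For $\cF\in D^b_c(Z,\FF_p)$, the complex $R\Gamma(\cZ_{\CC_p},\cF\otimes\cO^+/p)$ is almost bounded, with almost coherent cohomology over $S\otimes\cO_{\CC_p}/p$ \cite[Chapter 6]{Za}.
\item[(iii)] If $D$ is an excellent domain with absolute integral closure $D^+$, then $D^+/p$ is a Cohen--Macaulay $D/p$-module \cite[Theorem 1.1]{Bh1}.
\end{itemize}
The next lemma is a form of the perversity theorem of Bhatt and Lurie; see \cite[\S3]{Bh1}. We derive it from (i)--(iii).

\begin{Lemma}\label{Depth}
For $\cF\in D^b_c(Z,\ZZ_p)$, the complex $\Phi_1(\cF)$ is almost bounded. If $\cF/p\in\pD^{\geq j}$, then $\Ext^q_A(\Phi_1(\cF),A)$ is almost zero for $q>n-j$.
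\end{Lemma}
\begin{proof}
A derived $p$-complete $\cO_{K_\infty}$-module $G$ is almost zero if $G/pG$ is. Indeed, for $|p|<|\epsilon|<1$ we get $\epsilon G=(p/\epsilon)\epsilon G$, and derived Nakayama gives $\epsilon G=0$. We may therefore work modulo $p$. By almost purity, $R\Gamma(\cZ_\infty,\cF\otimes^L\cO^+/p)$ almost commutes with base change to $\CC_p$. The inclusion $\cO_{K_\infty}\to\cO_{\CC_p}$ splits up to any $\epsilon$ with $|\epsilon|<1$, because $\CC_p$ is of countable type. Put $\bar S=S/p$ and $N(-)=R\Gamma(\cZ_{\CC_p},-\otimes\cO^+/p)$. Boundedness follows from (ii), and it remains to study $\Ext^q_{\bar S}(N(\cF/p),\bar S)$.

We claim that $R\Gamma_\fm N(\cF/p)$ is almost concentrated in degrees $\geq j$ for every maximal ideal $\fm\subset\bar S$. Filter $\cF/p$ on $Z_{\overline\QQ_p}$ by dimension of supports. The factors are direct sums of complexes $R\iota_{y*}G_y$, where $\iota_y$ is the inclusion of a point of dimension $d$, and $G_y$ is a complex of Galois modules in degrees $\geq j-d$. Resolve $G_y$ by coinduced modules. As $N$ is left exact and commutes with filtered colimits of sheaves, it suffices to show that $R\Gamma_\fm N(R\iota_{\bar y*}\FF_p)$ is almost in degrees $\geq d$, for a geometric point $\bar y$ over $y$.

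Let $K/\QQ_p$ be a finite extension over which $y$ is defined, and let $D$ be the domain, quotient of $S\otimes\cO_K$, with generic point $y$. Then $R\iota_{\bar y*}\FF_p$ is the direct image of the constant sheaf on $\Spec D^+[1/p]$. Apply (i) to the finite covers and pass to the limit. Since the $p$-adic completion of $D^+$ is perfectoid, we find that $N(R\iota_{\bar y*}\FF_p)$ is almost isomorphic to $D^+/p$. The ring $D/p$ is zero or equidimensional of dimension $d$, so the claim follows from (iii).

Put $V=\cO_{\CC_p}/p$ and $\bar S_V=\bar S\otimes V$, a coherent ring. Let $S'$ be $\bar S$ or its completion at a maximal ideal. The module $\Hom_{\FF_p}(V,S')$ is flat over each $\bar S\otimes\cO_K/p$, because $V$ is free over the finite Gorenstein ring $\cO_K/p$. Hence it is flat over $\bar S_V$. By (ii), there is an almost isomorphism
$$\Ext^q_{\bar S_V}(N(\cF/p),\bar S_V)\otimes_{\bar S_V}\Hom_{\FF_p}(V,S')\to\Ext^q_{\bar S}(N(\cF/p),S').$$
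If $S'$ is a completion and $q>n-j$, the target is almost zero by the claim and local duality. As $S'$ ranges over the completions, the modules $\Hom_{\FF_p}(V,S')$ form a faithfully flat family. Therefore the first factor on the left is almost zero. We conclude by taking $S'=\bar S$.
\end{proof}

\begin{Prop}\label{Div}
Suppose that $\cF/p\in\pD^{\geq n-i}$. Then $H^qE(\cF)$ for $q>i$, and the cokernel of $g$ on $H^iE(\cF)$, are almost zero.
\end{Prop}
\begin{proof}
Call $\cP$ \emph{good} if $\Ext^q_A(\Phi(\cF,\cP),A)$ is almost zero for $q>i$. By Lemma \ref{Depth}, a sheaf with a finite filtration by copies of $\widehat\cO^+$ is good. This gives the first assertion.

We claim that the class of $g\in J$ is unimodular in $\cE$. This can be checked at the maximal ideals of the ring of integers of an affinoid perfectoid. Such an ideal has a perfect residue field $\kappa$ of characteristic $p$. The fiber of $\cE$ there is the cotangent space of $W(\kappa)\otimes S$ at a $\kappa$-point, and $g$ is nonzero in it by (\ref{Dich}).

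It follows that
\begin{equation}\label{gSeq}
0\to\cP_{b-1}\xrightarrow{\ g\ }\cP_b\to\cP_b/g\cP_b\to0
\end{equation}
is exact, and that its last term is filtered by the sheaves $\Sym^a\cE'$, where $\cE'=\cE/\widehat\cO^+g$. Exterior multiplication by $g$ gives a locally split resolution
$$0\to\cE'\to\wedge^2\cE\to\wedge^3\cE\to\cdots .$$
Apply $\Sym^a$ to the corresponding cosimplicial module. We obtain a locally split right resolution of $\Sym^a\cE'$, whose terms are filtered by copies of $\widehat\cO^+$ because of (\ref{Faltings}). A sheaf with a right resolution by good sheaves is good; here only finitely many terms matter for each $q$, since $A$ has finite injective dimension. So $\cP_b/g\cP_b$ is good. The second assertion follows from the long exact sequence of (\ref{gSeq}) by taking the limit over $b$.
\end{proof}

Next, we invert $p$. Let $\Phi_b^\gamma(\cF)$ be the fiber of $\gamma-1$ on $\Phi_b(\cF)[1/p]$, and let $E^\gamma(\cF)$ be the cone of $\gamma-1$ on $E(\cF)[1/p]$. These are functors on $D^b_c(Z,\QQ_p)$. Put $\Lambda=\QQ_p\oplus\QQ_p[-1]$, the cohomology of the Galois group of $K_\infty$. We write $R\Gamma_{\rm dR}$ for Hartshorne's algebraic de Rham cohomology \cite{Ha}.

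\begin{Prop}\label{Comparison}
Let $\pi:Y\to Z$ be proper. Then $\Phi^\gamma_b(R\pi_*\QQ_p)$ is a perfect complex over $A[1/p]$. For every closed point $z$ of $\Spec A[1/p]$, there is an isomorphism
$$\Rlim_b\big(\Phi^\gamma_b(R\pi_*\QQ_p)\otimes^L\kappa(z)\big)\cong R\Gamma_{\rm dR}(Y_z/\kappa(z))\otimes\Lambda,$$
which is natural in $Y$ and compatible with the maps from $\kappa(z)\otimes\Lambda$.
\end{Prop}
\begin{proof}
By (i), the complex $\Phi^\gamma_b(R\pi_*\QQ_p)$ is $R\Gamma(\cY_{\text{pro\'et}},\cP_b[1/p])$.

Suppose first that $Y$ is smooth, and let $\nu$ be the projection to the \'etale site. By \cite[Cor.~6.13 and Prop.~6.16]{Sc1}, the de Rham complexes of $\OB^+$ and $\OB$ satisfy the filtered Poincar\'e lemma, and $R\nu_*\gr^m\OB$ is $\cO\otimes\Lambda$ for $m=0$ and zero otherwise. Hence, for $m\geq0$, the subcomplex $\Omega^m[-m]$ of the resolution
$$\gr^m\OB^+\to\gr^{m-1}\OB^+\otimes\Omega^1\to\cdots\to\widehat\cO\otimes\Omega^m$$
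of $\widehat\cO(m)$ induces an isomorphism $\Omega^m[-m]\otimes\Lambda\cong R\nu_*\widehat\cO(m)$. For $m=0$ this says that $R\nu_*\widehat\cO=\cO\otimes\Lambda$. So the last term of the resolution accounts for all of $R\nu_*\widehat\cO(m)$, and induction gives $R\nu_*\gr^m\OB^+=0$ for $m>0$. Thus
\begin{equation}\label{Tate}
R\nu_*(\OB^+/{\rm Fil}^c)=\cO\otimes\Lambda\qquad(c\geq1).
\end{equation}

The completion of $\cO_Y\otimes S$ along the graph of $\pi$ is $\cO_Y[[\varepsilon]]$, where $\varepsilon_l=1\otimes x_l-\pi^*x_l\otimes1$. Using the $S$-linear de Rham differential, define
$$\Psi_b(Y)=R\Gamma\big(Y,\ \Omega_Y^\bullet[[\varepsilon]]/(\varepsilon)^{b-\bullet}\big).$$
This complex has coherent cohomology on $X$. By the Poincar\'e lemma, $\cP_b[1/p]$ is resolved by
$$\Omega^\bullet\otimes\OB^+[[\varepsilon]]/({\rm Fil}^1,\varepsilon)^{b-\bullet}.$$
Comparing the two complexes term by term, by (\ref{Tate}) and GAGA, we get a natural isomorphism
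\begin{equation}\label{PsiPhi}
\Psi_b(Y)\otimes_{\cO(X)}A[1/p]\otimes\Lambda\cong\Phi_b^\gamma(R\pi_*\QQ_p).
\end{equation}
By the Artin--Rees lemma and the flatness of $Y\times X$ over $X$, the complex $\Rlim_b(\Psi_b(Y)\otimes^L\kappa(z))$ is the de Rham cohomology of the formal completion of $Y\otimes\kappa(z)$ along $Y_z$. By definition, this is $R\Gamma_{\rm dR}(Y_z/\kappa(z))$.

For general $Y$, choose a proper hypercover $Y_\bullet\to Y$ with smooth terms. Both sides of the asserted isomorphism satisfy descent for it: the left one by cohomological descent for \'etale sheaves, and the right one by the comparison with singular cohomology \cite[IV.1]{Ha}. Totalizing (\ref{PsiPhi}) also shows that $\Phi^\gamma_b(R\pi_*\QQ_p)$ has coherent cohomology. It is bounded by Lemma \ref{Depth}, and so it is perfect. Naturality follows by choosing compatible hypercovers.
\end{proof}

Let $\cG\subset D^b_c(Z,\QQ_p)$ be the thick subcategory generated by the complexes $R\pi_*\QQ_p$ with $\pi$ proper. By Lemma \ref{Devissage}, applied with an embedding $\QQ_p\subset\CC$, it contains the perverse truncations of $\QQ_{p,Z}$.

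\begin{Cor}\label{Amplitude}
\hfill
\begin{itemize}
\item[\rm(a)] The map $\gamma-1$ is invertible on the fiber of $\alpha[1/p]:E(\ZZ_p)[1/p]\to R\Gamma_I(A[1/p])$.
\item[\rm(b)] If $\cF\in\cG\cap\pD^{\leq a}$, then $E^\gamma(\cF)\in D^{\geq n-a-1}$.
\end{itemize}
\end{Cor}
\begin{proof}
Let $\cF$ be a $\ZZ_p$-complex whose rationalization lies in $\cG$, and let $C$ be the fiber of $\gamma-1$ on $\Phi_b(\cF)$. Since $C[1/p]$ is perfect, there is a map to $C$ from a perfect $A$-complex that becomes an isomorphism after inverting $p$. Each cohomology module of its cone is derived $p$-complete and $p$-power torsion, so it is killed by a power of $p$ \cite{Bh2}. Hence $\RHom_A(C,A)[1/p]$ is the dual of $C[1/p]$. This shows that $E^\gamma(\cF)$ is the direct limit of the duals of the perfect complexes $\Phi^\gamma_b(\cF)$. In particular, the $\kappa(z)$-dual of $E^\gamma(\cF)\otimes^L\kappa(z)$ is $\Rlim_b(\Phi^\gamma_b(\cF)\otimes^L\kappa(z))$.

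We use two facts about a sequential direct limit $G$ of perfect complexes over $A[1/p]$. First, for a prime $\fp$ and a closed point $z\in V(\fp)$ outside a countable union of proper closed subsets, $G\otimes^L\kappa(z)$ and $G\otimes^L\kappa(\fp)$ have cohomology in the same degrees. Indeed, the ranks of the countably many transition maps on the cohomology of the fibers are generically constant. Such points $z$ exist, by Noether normalization and Baire's theorem on $\ZZ_p^d$. Second, if $G\otimes^L\kappa(\fp)\in D^{\geq e-{\rm ht}\,\fp}$ for all $\fp$, then $G\in D^{\geq e}$. Indeed, regularity gives $R\Gamma_\fp(G_\fp)\in D^{\geq e}$, and we can filter $G$ by codimension of supports.

For (a), we must show that $\alpha[1/p]$ induces an isomorphism on the cones of $\gamma-1$. By the two facts, it suffices to check this on closed fibers. Now $\Rlim_b(A/I^bA\otimes^L\kappa(z))$ is $\kappa(z)$ if $z\in Z$, and is zero otherwise. So the assertion is Proposition \ref{Comparison} for $Y=Z$.

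For (b), let $z\in Z$ be a closed point of $\Spec A[1/p]$ and let $\cF_z$ be the restriction of $\cF$ to $z$, extended by zero. The map
$$E^\gamma(\cF_z)\otimes^L\kappa(z)\to E^\gamma(\cF)\otimes^L\kappa(z)$$
is an isomorphism for $\cF=R\pi_*\QQ_p$, by Proposition \ref{Comparison} applied to $Y_z\to Y$. So it is an isomorphism for all $\cF\in\cG$. Suppose that $\cF_z\in D^{\leq s}$. Then $\Phi_b(\cF_z)[1/p]\in D^{\leq s}$ by almost purity, because $z_{K_\infty}$ is a finite union of perfectoid points. Therefore $E^\gamma(\cF)\otimes^L\kappa(z)\in D^{\geq-s-1}$. The fibers outside $Z$ are zero.

If $V(\fp)$ has dimension $d$, a general closed point of it satisfies $\cF_z\in D^{\leq a-d}$. Hence $E^\gamma(\cF)\otimes^L\kappa(\fp)\in D^{\geq d-a-1}$. Since ${\rm ht}\,\fp=n-d$, part (b) follows.
\end{proof}

\begin{Lemma}\label{Frob}
The operators $\partial^{[\beta]}$ act on $H^qE(\cF)$, and $H^q(E(\cF)\otimes^L\QQ_p/\ZZ_p)$ is a unit module. Both structures are natural in $\cF$ and compatible with $\gamma$ and $\alpha$. The first is $A_{\rm inf}$-linear and the second is semilinear. The action of $\partial^{[\beta]}$ given by the unit structure agrees with the one induced by the first structure.
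\end{Lemma}
\begin{proof}
Let $\sigma:S\to S'$ be finite free, or finite free modulo $p^k$ when we work with $E(\cF)/p^k$. Base change by $\sigma$ commutes with the construction of $E$. It replaces $\cP_b$ by $(\Ainf\otimes S')/J_\sigma^b$, where $J_\sigma$ is generated by $(1\otimes\sigma)(J)$.

Let $\sigma,\tau:S\to S[\varepsilon]/(\varepsilon)^N$ be the inclusion and the Taylor map. The ideals $J_\sigma$ and $J_\tau$ agree modulo $(\varepsilon)$, so their powers are cofinal. The identity of $\Ainf\otimes S'$ thus gives an isomorphism $\sigma^*E(\cF)\cong\tau^*E(\cF)$. Its coefficients are the operators $\partial^{[\beta]}$.

Modulo $p^k$, the map $\varphi$ acts on $S$. Let $\varphi_{\mathbb A}$ be the Frobenius automorphism of $\Ainf$. The automorphism $\varphi_{\mathbb A}\otimes1$ of $\Ainf\otimes S/p^k$ carries $J_\varphi$ to an ideal that equals $J^{[p]}$ modulo $p$. Since $J$ is locally generated by a bounded number of elements, the powers of this ideal are cofinal with those of $J$. We obtain isomorphisms $\varphi^*(E(\cF)/p^k)\cong E(\cF)/p^k$, compatible as $k$ varies.

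Both constructions commute with $\gamma$ and are the identity on the second tensor factor. So they are compatible with $\alpha$. They also commute with each other, because the first is induced by the identity. Thus, modulo $p^k$, the Taylor isomorphism for $(\sigma,\tau)$ is identified with the one for $(\sigma\varphi^e,\tau\varphi^e)$. The latter is the identity when $\sigma\varphi^e=\tau\varphi^e$, which proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Lattice}]
Put $j=n-i$ and $M=H^i_I(A)$. Let $\cF'$ be obtained from the perverse truncation $\tau^{\geq j}\ZZ_{p,Z}$ by factoring out the torsion of $\pH^j$. There is a triangle $\cF''\to\ZZ_{p,Z}\to\cF'$ with
$$\cF'/p\in\pD^{\geq j},\qquad \cF''\otimes\QQ_p\in\cG\cap\pD^{\leq j-1}.$$
Define
$$L=\big(\fn\otimes_{A_{\rm inf}}H^iE(\cF')\big)/(\gamma-1),$$
and let $\alpha:L\to M$ be induced by $E(\cF')\to E(\ZZ_p)\to R\Gamma_I(A)$. The functor $\fn\otimes-$ is exact and kills almost zero modules. So (1) follows from Proposition \ref{Div}.

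To prove (2), we invert $p$ throughout this paragraph. Then $\fn\otimes-$ has no effect, because $[\varpi]$ is a unit in $(A_{\rm inf}/\xi^b)[1/p]$. By Corollary \ref{Amplitude}(a), we have $H^iE(\ZZ_p)=M\oplus W$, where $\gamma-1$ is zero on $M$ and bijective on $W$. By Proposition \ref{Div}, the sequence
$$H^{i-1}E(\cF'')\to H^iE(\cF')\to M\oplus W\to H^iE(\cF'')\to0$$
is exact. Corollary \ref{Amplitude}(b) gives $E^\gamma(\cF'')\in D^{\geq i}$. Hence $\gamma-1$ is surjective on the first term and injective on the last. It follows that $M$ maps to zero in the last term, and that $\gamma-1$ is bijective on the kernel of $W\to H^iE(\cF'')$. Therefore $H^iE(\cF')\to M$ is surjective, and $\gamma-1$ is surjective on its kernel. This proves (2).

Let $U=L\otimes\QQ_p/\ZZ_p$. Since $H^{i+1}E(\cF')$ is almost zero,
$$U=\big(\fn\otimes_{A_{\rm inf}}H^i(E(\cF')\otimes^L\QQ_p/\ZZ_p)\big)/(\gamma-1).$$
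By Lemma \ref{Frob}, it only remains to show that $U$ is cofinite. By (2) and the same lemma, there is a map $H^i_I(S[1/p])\to U$ that commutes with the $\partial^{[\beta]}$ and whose image generates $U$ over $A$. It is surjective, because $U$ is $p$-power torsion. Its source is a holonomic module over the Weyl algebra of $\QQ[x_1,\dots,x_n]$, since holonomicity is preserved by local cohomology and by direct image. So the source has a filtration $G_k$, compatible with the Bernstein filtration, with $\dim_\QQ G_k\leq C(k+1)^n$. The $p$-torsion of any quotient group of $\QQ^r$ has dimension at most $r$. Hence the intersections of $U[p]$ with the images of the $G_k$ satisfy the hypotheses of Lemma \ref{Growth}. Thus $U[p]$ is $F$-finite over $\FF_p[x_1,\dots,x_n]$, and so over the \'etale algebra $S/p$.
\end{proof}

\begin{Teo}\label{Bounded}
Let $(A,g)$ satisfy Hypothesis \ref{H}, let $I\subset A$ be an ideal containing $g$, and let $M=H^i_I(A)$. In case (1), assume that $I$ is extended from $S$. Then:
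\begin{itemize}
\item[\rm(a)] $M/pM$ is an $F$-submodule of $H^i_I(A/p)$;
\item[\rm(b)] $M/gM$ is killed by a power of $p$.
\end{itemize}
\end{Teo}
\begin{proof}
Let $T=H^i_I(A[1/p]/A)$, and let $T_0\cong M\otimes\QQ_p/\ZZ_p$ be the image of $M[1/p]$ in $T$. We claim that $g$ is surjective on $M[1/p]$, and that there is a map $\alpha:L\to M$ with the following properties: $L=gL$, and $U=L\otimes\QQ_p/\ZZ_p$ is a $g$-power torsion cofinite unit module that maps onto $T_0$ by a morphism of unit modules $U\to T$.

In case (1), this is Theorem \ref{Lattice}. In case (2), the map $\ZZ_{(p)}\to A$ is regular, so $A$ is a filtered colimit of smooth $\ZZ_{(p)}$-algebras $S_\lambda$ \cite{Po1}. We may assume that $g$ and generators of $I$ come from every $S_\lambda$. Since $g\notin\fm_A^2$, the pair $(S_\lambda,g)$ is a model after inverting an element that is a unit in $A$. Let $L_\lambda$ be given by Theorem \ref{Lattice}, and put $U_\lambda=L_\lambda\otimes\QQ_p/\ZZ_p$. Then $M[1/p]$ is the directed union of the images of the modules $(L_\lambda\otimes A)[1/p]$, so $g$ is surjective on it. Likewise, $T_0$ is the directed union of the images of the modules $U_\lambda\otimes A$. These images are $p$-divisible unit submodules of $T$, by Remark \ref{Crystal}. Their $p$-torsion submodules stabilize by Theorem \ref{Fmod}(c), and two nested $p$-divisible torsion groups with the same $p$-torsion are equal. So we can take $L=L_\lambda\otimes A$ for one $\lambda$. The module $U[p]$ is the reduction modulo $p$ of the torsion free quotient of $L$. It is therefore a quotient of $U_\lambda[p]\otimes A$, and so it is $F$-finite. The claim is proved.

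In particular, $T_0$ is a unit submodule of $T$. Its preimage in $H^i_I(A/p)$ is $M/pM$, which proves (a).

The $p$-power torsion submodule of $M$ is a quotient of $H^{i-1}_I(A[1/p]/A)$. By Proposition \ref{Key}, the cokernel of $g$ on it is killed by a power of $p$. So it suffices to prove (b) for the image $\overline M$ of $M$ in $M[1/p]$. Let $T'=\ker(U\to T)$, and use Proposition \ref{Key} to choose $c$ with $p^cT'\subset gT'$.

Let $m\in\overline M$, and write $m=gy$ with $y\in M[1/p]$. Lift the class $\bar y\in T_0[g]$ to $u\in U$. Then $gu\in T'$, so $p^cgu=gt$ for some $t\in T'$. The element $p^cu-t$ is killed by $g$ and maps to $p^c\bar y$. Since $L=gL$, it lifts to an element $\ell\in L[1/p]$ with $g\ell=0$. Then $p^cy-\alpha(\ell)\in\overline M$, and $p^cm=g(p^cy-\alpha(\ell))\in g\overline M$.
\end{proof}

\section{Rings containing the rational numbers}

In this section, we replace the root of an $F$-module by a step of the Hodge filtration on local cohomology, which was studied by Musta\c t\u a and Popa \cite{MP}. The use of N\'eron--Popescu desingularization to pass to complex varieties in this problem appears in \cite{Mu}.

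Let $X$ be a smooth affine complex variety of dimension $N$, and let $Z$ be defined by $f=f_1,\dots,f_r$. Then $M=H^i_{(f)}(\cO_X)$ underlies a mixed Hodge module, whose dual is $\pH^{N-i}(\QQ^H_Z)(N)$ \cite{Sa2}. We index Hodge filtrations so that the one on $\cO_X$ starts at $F_0$. The \v Cech complex on $f$ is a complex of mixed Hodge modules, so it is strict, and $F_k(\cO_X[1/h])\subset h^{-k-1}\cO_X$; see \cite{MP}. Therefore
\begin{equation}\label{Pole}
F_kM\subset{\rm im}\big(H^i(f_1^{k+1},\dots,f_r^{k+1};\cO_X)\to M\big).
\end{equation}

\begin{Lemma}\label{Hodge}
Let $Y\subset X$ be smooth of codimension $n$, with ideal $(x_1,\dots,x_n)$, and let $V=M[(x_1,\dots,x_n)]$. Then $V\cap F_nM$ spans $V\otimes\kappa(t)$ for every closed point $t\in Y$.
\end{Lemma}
\begin{proof}
By Kashiwara's equivalence, $V$ underlies the mixed Hodge module on $Y$ that corresponds to $H^0_Y(M)$. Up to a fixed shift, its Hodge filtration is $V\cap F_\bullet M$. Hence
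$$V\otimes\kappa(t)=H^{N-n}\big(\iota_t^!H^0_Y(M)\big)$$
is a mixed Hodge structure.

Recall how one restricts a mixed Hodge module $W$ to a smooth divisor $s=0$ \cite[\S2]{Sa2}. The module $H^1\iota^!W=W/sW$ is the cokernel of the variation map between two graded pieces of the Kashiwara--Malgrange filtration, and these pieces carry the filtrations induced by $F_\bullet W$. So each step of the Hodge filtration of $W/sW$ lies in the image of the corresponding step for $W$. Applying this $N-n$ times, we find that $F^{N-k}(V\otimes\kappa(t))$ lies in the image of $V\cap F_kM$. The shift of indices can be read from the module $H^n_Y(\cO_X)$, for which $V=F_0$ and the fiber is $\QQ(-N)$.

It remains to show that $F^{N-n}(V\otimes\kappa(t))$ is the whole space. The dual of this Hodge structure is $H^{n-N}(P_t)(N)$, where $P$ is a quotient of $\pH^{N-i}(\QQ_Z^H)$. By Lemma \ref{Devissage} and the semisimplicity of pure Hodge modules, every composition factor $P'$ of $P$ is a direct summand of some $R\pi_*\QQ^H[m]$, with $\pi$ projective and $m\leq N$. So $H^{n-N}(P'_t)$ is a direct summand of $H^{n-N+m}(\pi^{-1}(t),\QQ)$. Its Hodge types $(a,b)$ satisfy $a\leq n-N+m\leq n$ \cite[Th\'eor\`eme 8.2.4]{De}. Therefore the Hodge types of $V\otimes\kappa(t)$ satisfy $a\geq N-n$.
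\end{proof}

\begin{Prop}\label{CharZero}
Let $R$ be a regular $\QQ$-algebra of dimension $d<\infty$, and let $I=(f_1,\dots,f_r)$. Let $G$ be the image of $H^i(f_1^{d+1},\dots,f_r^{d+1};R)$ in $H^i_I(R)$. Then $\Ass H^i_I(R)=\Ass G$, and so this set is finite.
\end{Prop}
\begin{proof}
Let $Q\in\Ass H^i_I(R)$, and let $x_1,\dots,x_n$ be a regular system of parameters of $R_Q$. Choose $0\neq m\in H^i_I(R_Q)$ killed by $Q$. By \cite{Po1}, there is a smooth $\QQ$-algebra $S$ mapping to $R_Q$ such that $f$ and $x$ come from $S$, and $m$ comes from $V=H^i_{(f)}(S)[(x)]$. Let $\fq$ be the preimage of $Q$. The elements $x_l$ are independent in $\fq S_\fq/\fq^2S_\fq$, so after localizing we may assume that they define a smooth subscheme of codimension $n$.

Let $G_S$ be the analogue of $G$ over $S$. An embedding $\kappa(\fq)\subset\CC$ gives a closed point of $\Spec(S\otimes\CC)$. By Lemma \ref{Hodge}, (\ref{Pole}) and the inequality $n\leq d$, the module $V\cap G_S$ spans $V\otimes\kappa(\fq)$. The map $V\to H^i_I(R_Q)[Q]$ is nonzero and factors through $V\otimes\kappa(\fq)$. So it is nonzero on $V\cap G_S$. Hence $G_Q$ contains a nonzero element killed by $Q$.
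\end{proof}

\section{Local cohomology of regular rings}

We do not have a global presentation of a regular ring as a hypersurface in an unramified ring. We begin by showing that the cokernels in Theorem \ref{Bounded} do not depend on such a presentation and descend from the completion.

Let $g$ be a nonzerodivisor in a ring $A$, let $I=(f)$ be an ideal of $A/g$, and let $\tilde f$ be a lift of $f$ to $A$. Put $M^i=H^i_{(g,\tilde f)}(A)$. There is an exact sequence
\begin{equation}\label{Hyper}
0\to M^i/gM^i\to H^i_I(A/g)\xrightarrow{\ \delta_g\ }M^{i+1}[g]\to0 .
\end{equation}
We denote its first term by $B(A/g)$, omitting $I$ and $i$. The $g$-adic filtration of the \v Cech complex on $\tilde f$ gives the Bockstein spectral sequence. It consists of submodules
$$0=B_1\subset B_2\subset\cdots\subset C_2\subset C_1=H^\bullet_I(A/g)$$
and $A/g$-linear differentials $d_r$ on $C_r/B_r$, with kernel $C_{r+1}/B_r$ and image $B_{r+1}/B_r$. It depends only on the rings $A/g^k$, and not on the lift $\tilde f$. The union of the $B_r$ is the image of $H^0_{(g)}H^i_{(\tilde f)}(A)$. Since $M^i$ surjects onto the latter module, we have $\bigcup_rB_r=B(A/g)$.

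\begin{Lemma}\label{Lift}
Let $(S,g)$ be a localization of a model. Let $(A,\fm)$ be a regular local ring with $p,g'\in\fm\setminus\fm^2$ that is $g'$-adically complete. Every ring map $S/g\to A/g'$ lifts to a map $S\to A$ that sends $g$ to a unit multiple of $g'$. Consequently, the induced map on local cohomology preserves $B_r$, $C_r$ and $B$, and commutes with $d_r$ up to a unit.
\end{Lemma}
\begin{proof}
A lift $\sigma$ exists by formal smoothness, and $\sigma(g)=ag'$ for some $a\in A$. Apply (\ref{Dich}) to $\fq=\sigma^{-1}(\fm)$. In the second case $\sigma(g)\notin\fm^2$, so $a$ is a unit. In the first case, some $\partial g/\partial x_l$ maps to a unit. Replacing $\sigma(x_l)$ by $\sigma(x_l)+g'$ then gives another lift, for which $a$ is changed by adding a unit. One of these two lifts has the required property.
\end{proof}

Let $R$ be a regular local ring of mixed characteristic $p$. By Popescu's theorem \cite{Po2}, it is a filtered colimit of regular local rings $R_\lambda$ essentially of finite type over $\ZZ$. We may take all the maps to be local, and we may assume that generators of $I$ come from every $R_\lambda$. Each $R_\lambda$ is a localization of $S/g$ for a model $(S,g)$. To see this, write it as the quotient of a localized polynomial ring by $c\geq1$ elements of a regular system of parameters. As in (\ref{Dich}), at least $c-1$ of them have independent differentials. We define $B_r(R)$, $C_r(R)$ and $B(R)$ as the unions of the images of the corresponding modules for the $R_\lambda$. These unions are directed by Lemma \ref{Lift}.

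\begin{Lemma}\label{Descent}
Let $R'=A/g$, where $(A,g)$ is as in Hypothesis \ref{H}(2). For every flat map $R\to R'$, we have $B(R')=B(R)\otimes_RR'$. In particular, $B(R)$ does not depend on the choices, and $B(R)_P=B(R_P)$ for every prime $P$ containing $p$.
\end{Lemma}
\begin{proof}
We show by induction on $r$ that $B_r(R')=B_r(R)\otimes R'$ and $C_r(R')=C_r(R)\otimes R'$. This holds for $r=1$, and the inclusions $\supset$ follow from Lemma \ref{Lift}. Assume the equalities for $r$. Applying $d_r$ to generators of $C_r(R')$ gives the equality for $B_{r+1}$.

Let $z\in C_{r+1}(R')$. Write $z=\sum c_jz_j$ with $c_j\in R'$ and $z_j\in C_r(R_\lambda)$, for a single $\lambda$. Let $w_j$ represent $d_rz_j$. Then $\sum c_jw_j\in B_r(R)\otimes R'$. By flatness, the vector $(c_j)$ is an $R'$-linear combination of vectors $(a_j)$ over $R$ with $\sum a_jw_j\in B_r(R)$. Each such relation holds over some $R_\mu$, and then $\sum a_jz_j\in C_{r+1}(R_\mu)$. This completes the induction.

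The last assertions follow by taking $R'$ faithfully flat over $R$ and over $R_P$, respectively.
\end{proof}

\begin{Prop}\label{OnePrime}
Let $R$ be a regular domain of characteristic $0$, let $H=H^i_I(R)$ with $I=(f)$, and let $p$ be a prime integer. There is a submodule $B^{(p)}\subset H$, killed by a power of $p$, such that $B^{(p)}_Q=B(R_Q)$ for every prime $Q$ containing $p$. Moreover:
\begin{itemize}
\item[\rm(a)] $\Supp B^{(p)}$ is closed;
\item[\rm(b)] only finitely many associated primes of $H/B^{(p)}$ contain $p$;
\item[\rm(c)] if $p$ is a nonzerodivisor on $H^i(f;R)$ and on its image in $H$, then $p$ is a nonzerodivisor on $H$.
\end{itemize}
\end{Prop}
\begin{proof}
We may assume that $R$ is a $\ZZ_{(p)}$-algebra. Let $K\subset H^{i-1}_I(R/p)$ be the image of $H^{i-1}(f;R/p)$, and let $\delta_p$ denote the connecting maps for multiplication by $p$. For a prime $Q\ni p$, put
$$N(Q)=\{e\in K_Q:\ \delta_p(e)\in B(R_Q)\}.$$
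By Lemma \ref{Descent}, $N(Q)_P=N(P)$ whenever $p\in P\subset Q$.

Given $Q$, choose a flat local map $R_Q\to R'=A/g$, with $(A,g)$ as in Hypothesis \ref{H}(2) and $QR'$ the maximal ideal. We use the notation of (\ref{Hyper}), with $M=M^i$. Since $H^{i-1}(f;R'/p)\cong H^i(g,\tilde f;A/p)$, the module $\delta_g(K\otimes R')$ is a root of $H^i_{(g,\tilde f)}(A/p)$. By Theorem \ref{Bounded}(a),
\begin{equation}\label{pSeq}
0\to M/pM\to H^i_{(g,\tilde f)}(A/p)\xrightarrow{\ \delta_p\ }M^{i+1}[p]\to0
\end{equation}
is an exact sequence of $F$-modules. We have $\delta_p\delta_g=-\delta_g\delta_p$. So, by (\ref{Hyper}) and (\ref{pSeq}), $\delta_p(e)\in B(R')$ if and only if $\delta_g(e)\in M/pM$. Together with Lemma \ref{Descent}, this shows that
\begin{equation}\label{TheRoot}
\delta_g(N(Q)\otimes R')\ \text{ is a root of }M/pM .
\end{equation}

\emph{Construction of $B^{(p)}$.} Fix a prime $Q_0\ni p$, and choose $e_1,\dots,e_s\in K$ that generate $N(Q_0)$. By the definition of $B(R_{Q_0})$, there are $v\notin Q_0$, a model $(S,g_0)$ with $S/g_0$ free of $p$-torsion, and a map $S/g_0\to R_v$, with the following properties: $f$ and the $e_j$ come from $S/g_0$, and $\delta_p(e_j)\in B(S/g_0)$. Thus $\delta_{g_0}(e_j)$ is the reduction modulo $p$ of an element $m_j$ of $M_S=H^i_{(g_0,\tilde f)}(S)$.

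The module $B(S/g_0)=M_S/g_0M_S$ is $p$-power torsion, by Kashiwara's equivalence for the smooth divisor $g_0=0$ in $\Spec S[1/p]$. So it does not change on extending scalars to the $p$-adic completion of $S$, and it is killed by a power of $p$ by Theorem \ref{Bounded}(b). Let $B_0\subset H_v$ be the submodule generated by its image.

Let $N_0\subset K$ be generated by the $e_j$. By Lemmas \ref{Lift} and \ref{Descent}, we have $(N_0)_Q\subset N(Q)$ whenever $p\in Q$ and $v\notin Q$. Suppose that this inclusion is strict, and let $P$ be a minimal prime of the quotient. Then $P\in\Ass(K/N_0)$ and $(N_0)_P\neq N(P)$, so $P\not\subset Q_0$. Since $\Ass(K/N_0)$ is finite, we can change $v$ so that $(N_0)_Q=N(Q)$ for all such $Q$.

For such a $Q$, choose a map $S\to A$ as in Lemma \ref{Lift}. The image of $(M_S/pM_S)\otimes A$ in $M/pM$ is an $F$-submodule, by Theorem \ref{Bounded}(a). It contains the root (\ref{TheRoot}), so it is all of $M/pM$. Hence
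$$B(R')=B_0\otimes R'+pB(R').$$
As $B(R')$ is killed by a power of $p$, by Theorem \ref{Bounded}(b), we get $B(R')=B_0\otimes R'$. Therefore $(B_0)_Q=B(R_Q)$. It follows that the modules $B_0$, for the various $Q_0$, glue with the zero submodule on $\Spec R[1/p]$ to a submodule $B^{(p)}\subset H$. By quasi-compactness, it is killed by a power of $p$.

\emph{Proof of (a).} Keep the notation above. We have $(B_0)_Q=0$ if and only if $B(R')/pB(R')=M/(p,g)M$ is zero. By Lemma \ref{RootDiv} and (\ref{TheRoot}), this happens if and only if $m_1,\dots,m_s$ map to zero in $(B_0/pB_0)_Q$. So $\Supp B_0$ is the support of a finitely generated module.

\emph{Proof of (b).} Let $\overline K$ be the image of $\delta_p(K)$ in $H/B^{(p)}$; it is finitely generated. Let $Q\ni p$ be an associated prime of $H/B^{(p)}$. By (\ref{Hyper}), we have $(H/B^{(p)})\otimes R'\cong M^{i+1}[g]$. So $\fm_A$ is associated to $M^{i+1}[p]$. By (\ref{pSeq}), this $F$-module has the root $\delta_p\delta_g(K\otimes R')\cong\overline K\otimes R'$. Hence $\fm_A$ is associated to $\overline K\otimes R'$, and $Q\in\Ass\overline K$.

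\emph{Proof of (c).} The first hypothesis says that $H^{i-1}(f;R)\to H^{i-1}(f;R/p)$ is surjective, as in the proof of \cite[Theorem 3.1]{BBLSZ}. So $\delta_p(K)=0$, and the proof of (b) shows that $H/B^{(p)}$ has no $p$-torsion. Moreover, the root (\ref{TheRoot}) is the image in $M/pM$ of $H^{i-1}(f;R')\cong H^i(g,\tilde f;A)$. The composite
$$H^i(g,\tilde f;A)\to M/gM=B(R')\subset H\otimes R'$$
factors through $H^i(f;R')$, and its image is killed by a power of $p$. By the second hypothesis, it is zero. Thus the root lies in $g(M/pM)$, and $M/(p,g)M=0$ by Lemma \ref{RootDiv}. Theorem \ref{Bounded}(b) gives $B(R')=0$. As $Q$ was arbitrary, $B^{(p)}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainOne}]
A regular ring is a finite product of domains, so we may assume that $R$ is a domain. In positive characteristic we take $B=0$, by \cite{HS}. Assume that $R$ has characteristic $0$.

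The module $H^i(f;R)$ and its image in $H$ are finitely generated, so they have finitely many associated primes. By Proposition \ref{OnePrime}(c), the set $\Sigma$ of prime integers that are zerodivisors on $H$ is finite. Put $B=\bigoplus_{p\in\Sigma}B^{(p)}$. Then (1), (3) and the first assertion of (2) follow from Proposition \ref{OnePrime}.

If $R_Q$ is unramified, we can take $R'$ to be a power series ring over $W(k)$ and $A=R'[[g]]$. All the Bockstein differentials then vanish, so $B_Q=0$ by Lemma \ref{Descent}. This completes the proof of (2).

Finally, the associated primes of $H/B$ that contain no prime integer correspond to those of $H^i_I(R\otimes\QQ)$. Hence (4) follows from (3) and Proposition \ref{CharZero}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainTwo}]
We have $\Supp H=\Supp B\cup\Supp(H/B)$. The first set is closed by Theorem \ref{MainOne}(2). The second is closed by Theorem \ref{MainOne}(4).
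\end{proof}

\end{document}
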